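\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[section]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[margin=1in]{geometry}

\title{Better Trade-offs for Approximating Bandwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\heading}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\bw}{\mathrm{bw}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\floatname{algorithm}{Pseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We ask how well the {\sc Bandwidth} of an $n$-vertex graph can be approximated in time\footnote{Factors polynomial in $n$ are hidden in $O^*$, and $\log$ is to base 2.} $O^*(2^{n/r})$. Cygan, Kowalik, Pilipczuk and Wykurz achieved the ratio $4r-1$. We give a randomized polynomial-space algorithm with ratio $O(\sqrt{\log r})$ for all $2\le r\le n^{1/9}$. It rounds a semidefinite program whose solution has been decorrelated by a sequence of guesses.

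To cover larger $r$, we give a deterministic polynomial-time $O(\log^2 n)$-approximation. The best previous polynomial-time ratio was $O(\log^3 n\,(\log\log n)^{1/4})$. This algorithm also shows that bandwidth exceeds local density by a factor of only $O(\log^2 n)$. Together, the two algorithms give ratio $O(\log^2 r)$ in time $O^*(2^{n/r})$ for every $r\ge 2$.
\end{abstract}

\noindent
{\bf Classification: Algorithms and data structures; approximation; exponential-time algorithms}

\section{Introduction}

\heading{Motivation}
In the {\sc Bandwidth} problem we are given a graph $G=(V,E)$ with $n$ vertices. We look for an \emph{ordering}, i.e.\ a bijection $\pi:V\to\{1,\ldots,n\}$, that minimizes $\max_{uv\in E}|\pi(u)-\pi(v)|$. The minimum is denoted $\bw(G)$. Dubey, Feige and Unger~\cite{dfu} proved that every constant ratio is NP-hard to achieve. They also proved that, for some $c>0$, ratio $c\sqrt{\log n/\log\log n}$ in polynomial time would put NP in quasi-polynomial time.

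It is therefore natural to pay for accuracy with time. Cygan, Kowalik, Pilipczuk and Wykurz~\cite{ckpw} (see also~\cite{cp}) gave a $(4r-1)$-approximation in time $O^*(2^{n/r})$ and polynomial space, for every positive integer $r$. As far as we know, the linear dependence on $r$ has not been improved. Their scheme reaches ratio $\rho$ in time $2^{O(n/\rho)}$. We reach it in time $2^{n/2^{\Omega(\rho^2)}}$, for $\rho$ between a large constant and $\Theta(\sqrt{\log n})$. Table~\ref{tab:results} lists our results.

\begin{table}[ht]
\begin{center}
\begin{tabular}{|l|c|c|l|}\hline
Source & Approximation & Range of $r$ & Time bound\\ \hline\hline
\cite{ckpw} & $4r-1$ & $r\in\mathbb{N}$ & $O^*(2^{n/r})$\\ \hline
\cite{lee} & $O(\log^3 n\,(\log\log n)^{1/4})$ & -- & polynomial, randomized\\ \hline\hline
Theorem~\ref{th:sqrt} & $O(\sqrt{\log r})$ & $2\le r\le n^{1/9}$ & $O^*(2^{n/r})$, randomized\\ \hline
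Theorem~\ref{th:poly} & $O(\log^2 n)$ & -- & polynomial, deterministic\\ \hline
Corollary~\ref{cor:all} & $O(\log^2 r)$ & $r\ge 2$ & $O^*(2^{n/r})$, randomized\\ \hline
\end{tabular}
\end{center}
\caption{Earlier and new guarantees. All the algorithms use polynomial space.}
\label{tab:results}
\end{table}

\heading{Guessing and Rounding}
Suppose the positions are split into buckets of size $\bw(G)$. If there are many buckets, divide and conquer is fast enough. If there are few, we solve a semidefinite program that assigns to each vertex a distribution over buckets. We round it with a Gaussian vector so that adjacent vertices always land in equal or adjacent buckets, while the expected size of a bucket grows by a factor of $O(\sqrt{\log r})$. The exponential time is spent on finding a solution with weak correlations. For such a solution no bucket is much larger than its expectation.

The same trade-off was obtained for {\sc Sparsest Cut} and {\sc Balanced Separator} by Manurangsi and Trevisan~\cite{mt}. They combine the conditioning technique of~\cite{brs,rt} with the structure theorem of Arora, Rao and Vazirani~\cite{arv}, and we follow this general plan. We replace conditioning by an energy argument in the style of Frieze and Kannan~\cite{fk}, which keeps the space polynomial. As we must control all buckets at once, we also replace the structure theorem by a direct analysis of the Lipschitz envelope of a Gaussian projection. Related maxima of Gaussian projections occur in the proof of the structure theorem; see~\cite{rothvoss}.

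\heading{Partitions and Discrepancy}
Our polynomial-time algorithm partitions the graph at each distance scale and shifts every cluster along the line. Random shifts of padded clusters go back to Rao~\cite{rao}, and the padding is adapted to the growth of balls as in measured descent~\cite{klmn}. We do not leave the shifts to chance. We fix them scale by scale with the method of Beck and Fiala~\cite{bf}, so that the loss at each scale is only additive.

\heading{Related Work}
The first polylogarithmic ratio is due to Feige~\cite{feige}. It was improved by Dunagan and Vempala~\cite{dv} and then by Lee~\cite{lee}. For trees, Gupta~\cite{gupta} obtained $O(\log^{2.5}n)$, and for caterpillars Feige and Talwar~\cite{ft} obtained $O(\log n/\log\log n)$. Blum et al.~\cite{bkrv} gave a semidefinite programming algorithm with ratio $O(\sqrt{n/\bw(G)}\log n)$. F\"urer, Gaspers and Kasiviswanathan~\cite{fgk} gave a $2$-approximation in time $O(1.9797^n)$. A parameterized approximation was found by Chudnovsky, Lokshtanov and Nevo~\cite{cln}.

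Two recent manuscripts, by OpenAI~\cite{openai} and by Anthropic, claim to refute the Exponential Time Hypothesis (ETH). They claim that 3-SAT can be solved in time $2^{O(n\log\log n/\sqrt{\log n})}$; see the account in~\cite{mit}. If so, a simple reduction gives ratio $1+\epsilon$ for every constant $r$ (Proposition~\ref{prop:eth}). This route does not reach $r\ge\sqrt{\log n}$, and our theorems do not depend on these claims.

\heading{Organization of the Paper}
Section~\ref{sec:layouts} fixes notation and treats graphs of small bandwidth. The two algorithms are in Sections~\ref{sec:sqrt} and~\ref{sec:poly}. Section~\ref{sec:remarks} contains complexity remarks and says what remains open.

\section{Layouts}
\label{sec:layouts}

\subsection{The Framework}

A \emph{layout} is any function $f:V\to\Z$, and the sets $f^{-1}(i)$ are its \emph{buckets}. Its \emph{stretch} is $\max_{uv\in E}|f(u)-f(v)|$, and its \emph{load} is the size of the largest bucket. Sorting the vertices by $f$ gives the following.

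\begin{proposition}\label{prop:sort}
A layout of stretch $q$ and load $m$ yields an ordering of bandwidth less than $(q+1)m$.
\end{proposition}

Conversely, let $\pi$ be an optimal ordering and let $q,m$ be positive integers with $qm\ge\bw(G)$. Then $v\mapsto\lceil\pi(v)/m\rceil$ has stretch at most $q$ and load at most $m$.

Components can be ordered one after another, so we assume that $G$ is connected and $n\ge2$. We also assume that $b=\bw(G)$ is known, since we can try all values and keep the best ordering found.

\subsection{Graphs of small bandwidth (warm-up)}

The next lemma is a variant of the divide-and-conquer algorithm in~\cite{fgk}.

\begin{lemma}\label{lem:small}
Let $qm\ge b$ and $k=\lceil n/m\rceil\ge2$. A layout of stretch at most $q$ and load at most $m$ can be found in time $O^*(2^{O(qm\log^2k)})$ and polynomial space.
\end{lemma}

\begin{proof}
A \emph{state} of index $i\in\{0,\ldots,k\}$ is a chain $X_i\subseteq\dots\subseteq X_{i+q}\subseteq V$ such that $|X_j|=\min\{jm,n\}$ and all neighbors of $X_i$ lie in $X_{i+q}$. States of indices $i$ and $i+1$ are \emph{compatible} if they agree on $X_{i+1},\ldots,X_{i+q}$. A sequence of compatible states of indices $0,\ldots,k$ gives the required layout $f(v)=\min\{j:v\in X_j\}$.

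The prefixes $X_j^*$ of an optimal ordering form such a sequence; put $X_j^*=\emptyset$ for $j\le0$. Let $i<k$. Since $G$ is connected, $X^*_i$ is the union of those components of $G-(X^*_{i+q}\setminus X^*_i)$ that meet $X^*_i\setminus X^*_{i-q}$. Hence the state of index $i$ is determined by the $2q$ sets $X^*_j\setminus X^*_{j-1}$, $i-q<j\le i+q$, each of size at most $m$. So for each index we can enumerate, in polynomial space, at most $(ek)^{2qm}$ states that include the correct one. We search for a compatible sequence by trying all end states, then all middle states, and recursing on both halves. The recursion has depth $O(\log k)$.
\end{proof}

\section{$O(\sqrt{\log r})$-approximation in $O^*(2^{n/r})$-time}
\label{sec:sqrt}

In this section $k=\lceil n/b\rceil$. We fix a layout $f^*:V\to\{1,\ldots,k\}$ of stretch at most 1 and load at most $b$. Our goal is a layout of stretch at most 1 and load $O(b\sqrt{\log r})$.

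\subsection{The relaxation}

The elements of $P=V\times\{0,\ldots,k\}$ are called \emph{points}, and $N=|P|\le2nk$. For $0\le i<k$ we put an \emph{arc} from $(u,i)$ to $(v,i+1)$ whenever $u=v$ or $uv\in E$. Define $\xi\in\{0,1\}^P$ by setting $\xi_{(v,i)}=1$ exactly when $f^*(v)\le i$. Then $\xi$ does not decrease along arcs.

For a vector $p\in\mathbb{R}^P$ and a symmetric matrix $M\in\mathbb{R}^{P\times P}$ write
\[
\Sigma=M-pp^T,\qquad d(x,y)=M_{xx}+M_{yy}-2M_{xy},\qquad \mu_v(i)=p_{(v,i)}-p_{(v,i-1)}.
\]
Let $\calK$ be the set of pairs $(p,M)$ such that
\begin{itemize}
\item $\Sigma\succeq0$, and $M_{xx}=p_x$ for all $x\in P$;
\item $d$ satisfies the triangle inequality, and $d(x,y)=p_y-p_x$ for every arc from $x$ to $y$;
\item $p_{(v,0)}=0$ and $p_{(v,k)}=1$ for all $v$, and $\sum_v\mu_v(i)\le b$ for $i=1,\ldots,k$.
\end{itemize}
This is the feasible set of a semidefinite program of polynomial size.\footnote{As is customary, we treat solutions of semidefinite programs and Gaussian variables as exact. Polynomially many bits suffice: the one step sensitive to small errors is the comparison with $1/2$ in~\eqref{eq:round}, and this threshold may be perturbed slightly at random.} It is convex and compact, and it contains $(\xi,\xi\xi^T)$. Given $(p,M)\in\calK$, choose vectors $z_x$ with $\langle z_x,z_y\rangle=\Sigma_{xy}$. Then
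\begin{equation}\label{eq:vectors}
\|z_x\|^2=p_x(1-p_x)\le\tfrac14,\qquad d(x,y)=\|z_x-z_y\|^2+(p_x-p_y)^2.
\end{equation}
In particular $d\ge0$, and so $\mu_v(i)\ge0$.

\subsection{Removing correlations}

We want a solution for which the operator norm $\|\Sigma\|$ is small. For $c\in\mathbb{R}^P$ let
\[
S_c(p,M)=M-pc^T-cp^T+cc^T=\Sigma+(p-c)(p-c)^T.
\]
This matrix is an affine function of $(p,M)$, and $S_c\succeq\Sigma\succeq0$ on $\calK$. We can minimize $\|S_c\|$ over $\calK$ by semidefinite programming. If the minimum exceeds $\lambda$, then by the minimax theorem there is a matrix $W$, computable from the dual program, such that
\begin{equation}\label{eq:dual}
W\succeq0,\qquad \mathrm{tr}\,W=1,\qquad \mathrm{tr}(WS_c(p,M))>\lambda\quad\text{for all }(p,M)\in\calK.
\end{equation}
Pseudocode~\ref{alg:guess} uses $W$ to guess a direction that moves $c$ towards $\xi$.

\begin{algorithm}[ht]
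\caption{\label{alg:guess}Searching for a solution with $\|\Sigma\|\le\lambda$.}
\begin{algorithmic}[1]
\State $c\gets(\frac12,\ldots,\frac12)$
\For{$t\gets0$ {\bf to} $\lfloor N/\lambda\rfloor$}
\State {\bf if} some $(p,M)\in\calK$ has $\|S_c(p,M)\|\le\lambda$ {\bf then return} $(p,M)$
\State Find $W$ satisfying~\eqref{eq:dual} and write $W=\sum_iw_iu_iu_i^T$ with orthonormal $u_i$.
\State $u\gets\sum_i\epsilon_i\sqrt{w_i}\,u_i$, where the $\epsilon_i$ are independent uniform signs
\State $c\gets c+\frac{\sqrt\lambda}{2}u$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:guess}
Let $\lambda\ge1$. Pseudocode~\ref{alg:guess} runs in polynomial time. With probability at least $11^{-N/\lambda}$ it returns $(p,M)\in\calK$ with $\|\Sigma\|\le\lambda$.
\end{lemma}

\begin{proof}
Any returned solution has $\|\Sigma\|\le\|S_c\|\le\lambda$. Consider an iteration that does not return, and let $Z=\langle u,\xi-c\rangle$. Applying~\eqref{eq:dual} to $(\xi,\xi\xi^T)$ gives
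\[
\|\xi-c\|^2\ge(\xi-c)^TW(\xi-c)=\E Z^2>\lambda.
\]
As $Z$ is a weighted sum of independent signs, $\E Z^4\le3(\E Z^2)^2$. The Paley--Zygmund inequality gives $\Pr[Z^2\ge\lambda/4]\ge3/16$. By symmetry, $Z\ge\sqrt\lambda/2$ with probability at least $3/32>1/11$. In that case we call the update \emph{good}. Since $\|u\|=1$, a good update decreases $\|\xi-c\|^2$ by $\sqrt\lambda Z-\lambda/4\ge\lambda/4$.

Initially $\|\xi-c\|^2=N/4$. After $\lfloor N/\lambda\rfloor$ good updates this quantity would be less than $\lambda$, and then the procedure must return.
\end{proof}

\subsection{Rounding}

Fix $(p,M)\in\calK$ with $\|\Sigma\|\le\lambda$, where $\lambda\ge1$. Put $\tau=\sqrt{\ln(20\lambda k)}$ and $L=40\tau\ge40$. Draw a standard Gaussian vector $g$, and let $\psi(y)$ be $\langle g,z_y\rangle$ truncated to the interval $[-\tau,\tau]$. Define
\begin{equation}\label{eq:round}
\eta(x)=\max_{y\in P}\Bigl(\frac{\psi(y)}{L}-d(x,y)\Bigr),\qquad
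\varphi(x)=p_x+\eta(x),\qquad
f(v)=\min\{i:\varphi(v,i)\ge\tfrac12\}.
\end{equation}

\begin{lemma}\label{lem:round}
The layout $f$ has stretch at most $1$. If $\lambda^2k^4\le n$, then its load is at most $10Lb$ with probability at least $3/4$.
\end{lemma}

\begin{proof}
We have $|\eta(x)|\le1/40$, the lower bound coming from $y=x$. Hence $f$ is well defined and takes values in $\{1,\ldots,k\}$. By the triangle inequality, $|\eta(x)-\eta(y)|\le d(x,y)$. So for an arc from $x$ to $y$,
\begin{equation}\label{eq:arc}
0\le\varphi(y)-\varphi(x)\le2(p_y-p_x).
\end{equation}
If $uv\in E$ and $f(u)=i<k$, then $\varphi(v,i+1)\ge1/2$ and so $f(v)\le i+1$. This proves the bound on the stretch.

Call a point $x$ \emph{central} if $1/4\le p_x\le3/4$. Say that $x$ and $y$ are \emph{close} if $d(x,y)\le1/20$.

\medskip\noindent{\bf Claim 1.}
If $x$ is central and $y$ is close to $x$, then $\langle z_x,z_y\rangle\ge\|z_x\|/5>1/12$. A central point is close to at most $36\lambda$ points, and any point is close to at most $36\lambda$ central points.

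\medskip\noindent
Indeed, \eqref{eq:vectors} gives $\|z_x\|\ge\sqrt3/4$ and $\|z_x-z_y\|\le1/\sqrt{20}$. Thus
\[
\langle z_x,z_y\rangle\ge\|z_x\|(\|z_x\|-\|z_x-z_y\|)\ge\|z_x\|/5.
\]
Both counting statements follow, because $\sum_y\langle z_x,z_y\rangle^2\le\lambda\|z_x\|^2\le\lambda/4$ for every point $x$.

\medskip
The maximum in~\eqref{eq:round} is attained at a point close to $x$, since all other terms are less than $-1/40$. For central $x$ we consider its untruncated version
\[
\tilde\eta(x)=\max_{y\text{ close to }x}\Bigl(\frac{\langle g,z_y\rangle}{L}-d(x,y)\Bigr),
\]
and we call $x$ \emph{exceptional} if $\eta(x)\ne\tilde\eta(x)$. A given $\langle g,z_y\rangle$ is truncated with probability at most $2e^{-2\tau^2}=2/(20\lambda k)^2$. There are at most $nk$ central points. So the expected number of exceptional points is at most $72\lambda nk/(20\lambda k)^2\le b/5$. With probability at least $4/5$ there are at most $b$ of them.

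\medskip\noindent{\bf Claim 2.}
If $x$ is central and $I$ is an interval of length $|I|$, then $\Pr[\tilde\eta(x)\in I]\le2L|I|$.

\medskip\noindent
Write $g=g^\perp+tz_x/\|z_x\|$ with $g^\perp$ orthogonal to $z_x$, and condition on $g^\perp$. By Claim~1, every term in the definition of $\tilde\eta(x)$ increases with $t$ at rate at least $1/(5L)$. The same is then true of the maximum. So $\tilde\eta(x)\in I$ confines the standard Gaussian $t$ to an interval of length at most $5L|I|$. The claim follows from $5/\sqrt{2\pi}<2$.

\medskip
Now fix $i\in\{1,\ldots,k\}$ and write $x_v=(v,i)$. At most $10b$ vertices have $\mu_v(i)>1/10$. Let $v$ be any other vertex with $f(v)=i$, so that $\varphi(v,i-1)<1/2\le\varphi(x_v)$. Then $\frac12-\frac1{40}\le p_{x_v}<\frac12+\frac1{40}+\frac1{10}$, so $x_v$ is central. Moreover, by~\eqref{eq:arc},
\[
\eta(x_v)\in I_v:=\bigl[\tfrac12-p_{x_v},\ \tfrac12-p_{x_v}+2\mu_v(i)\bigr].
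\]
Let $\chi_v:\mathbb{R}\to[0,1]$ equal $1$ on $I_v$, equal $0$ at distance at least $1/k$ from $I_v$, and be linear on the two remaining intervals. Put $Y_i=\sum_v\chi_v(\tilde\eta(x_v))$. Here and below we sum over those $v$ for which $x_v$ is central. If there are at most $b$ exceptional points, then
\begin{equation}\label{eq:bucket}
|f^{-1}(i)|\le11b+Y_i.
\end{equation}
By Claim~2, $\E Y_i\le2L\sum_v(2\mu_v(i)+2/k)\le8Lb$.

It remains to show that $Y_i$ is concentrated. We use the Gaussian Poincar\'e inequality: $\mathrm{Var}\,Y\le\E\|\nabla Y\|^2$ for every Lipschitz function $Y$ of a standard Gaussian vector (see e.g.~\cite[Chapter~3]{blm}). Let $y(v)$ attain the maximum in $\tilde\eta(x_v)$, and let $\alpha_v=\chi_v'(\tilde\eta(x_v))$. Almost everywhere, $\nabla Y_i=L^{-1}\sum_v\alpha_vz_{y(v)}$. By Claim~1, each point is equal to $y(v)$ for at most $36\lambda$ vertices $v$. Hence
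\[
\|\nabla Y_i\|^2\le\frac{\lambda}{L^2}\sum_{y\in P}\Bigl(\sum_{v:\,y(v)=y}\alpha_v\Bigr)^2\le\frac{36\lambda^2}{L^2}\sum_v\alpha_v^2.
\]
The derivative $\chi_v'$ is $\pm k$ on two intervals of length $1/k$ and zero elsewhere. So $\E\alpha_v^2\le4Lk$ by Claim~2, and $\mathrm{Var}\,Y_i\le144\lambda^2nk/L$. By Chebyshev's inequality and $b\ge n/k$,
\[
\Pr[Y_i>9Lb\text{ for some }i]\le k\cdot\frac{144\lambda^2nk}{L^3b^2}\le\frac{144\lambda^2k^4}{L^3n}\le\frac1{400}.
\]
Together with~\eqref{eq:bucket}, this bounds the load by $11b+9Lb\le10Lb$ with probability at least $4/5-1/400$.
\end{proof}

\subsection{Choosing the parameters}

Let $2\le r\le n^{1/9}$. With $q=1$ and $m=b$, Lemma~\ref{lem:small} gives a $2$-approximation in time $O^*(2^{O(n\log^2k/k)})$. For a suitable absolute constant $C$, this is $O^*(2^{n/r})$ whenever $k\ge Cr\log^2r$.

Assume now that $k<Cr\log^2r$, and put $\lambda=8rk$. Then $\lambda^2k^4=O(r^8\log^{12}r)=O(n^{8/9}\log^{12}n)$. This is at most $n$ once $n$ exceeds an absolute constant, and smaller graphs are solved by brute force. Also $11^{N/\lambda}\le11^{n/(4r)}\le2^{n/r}$. By Lemmas~\ref{lem:guess} and~\ref{lem:round}, one run of Pseudocode~\ref{alg:guess} followed by~\eqref{eq:round} gives bandwidth less than $20Lb$ with probability at least $\frac34 2^{-n/r}$. Here $L=40\sqrt{\ln(160rk^2)}=O(\sqrt{\log r})$. We make $O^*(2^{n/r})$ independent runs and keep the best ordering.

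If the input is disconnected, we treat a component with $n'$ vertices using $r'=\max\{2,rn'/n\}$. Then $r'\le r$ and $n'/r'\le n/r$, and $r'\le(n')^{1/9}$ unless $n'<2^9$. We have proved the following.

\begin{theorem}\label{th:sqrt}
For every $2\le r\le n^{1/9}$, a randomized algorithm finds an ordering of bandwidth $O(\sqrt{\log r})\cdot\bw(G)$ with probability at least $1-2^{-n}$. It runs in $O^*(2^{n/r})$ time and polynomial space.\qed
\end{theorem}

\section{$O(\log^2n)$-approximation in polynomial time}
\label{sec:poly}

Let $B(v,t)$ and $B(S,t)$ be the sets of vertices within distance $t$ in $G$ of a vertex $v$ and of a set $S$, respectively. The \emph{local density} of $G$ is $D=\max_{v\in V,\,t\ge1}|B(v,t)|/t$. Since $|B(v,t)|\le2bt+1$, we have $D\le3b$. Put $J=\lceil\log(n/D)\rceil$. We will build a layout of stretch $O(\log n)$ and load $O(D(J+1))$.

\subsection{Partitions}

For each \emph{scale} $j=1,\ldots,J$ we give the edges integer lengths:
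\[
\ell_j(uv)=64\bigl(2+\lceil\max\{\gamma_j(u),\gamma_j(v)\}\rceil\bigr),\qquad\text{where}\quad
\gamma_j(u)=\log\frac{|B(u,2^{j+3})|}{|B(u,2^{j-4})|}.
\]
By telescoping, $\sum_j\gamma_j(u)\le7\log n$. Thus
\begin{equation}\label{eq:lengths}
\sum_{j=1}^J\ell_j(uv)=O(\log n)\qquad\text{for every edge }uv.
\end{equation}
Let $d_j$ be the shortest-path metric with lengths $\ell_j$. The notation $B(\cdot,\cdot)$ always refers to the unweighted graph.

We will choose a partition $\calC_j$ of $V$ into \emph{clusters}. Write $C_j(v)$ for the cluster of $v$, and put
\[
\phi_j(v)=\min\{2^j,\ d_j(v,V\setminus C_j(v))\}.
\]
We say that $v$ is \emph{padded} at scale $j$ if $\phi_j(v)=2^j$. Vertices that are not padded at several consecutive scales are penalized by weights. Let $\omega_0(v)=1$, and let
\[
\omega_j(v)=\begin{cases}1&\text{if $v$ is padded at scale $j$,}\\ 4\omega_{j-1}(v)&\text{otherwise.}\end{cases}
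\]
For $S\subseteq V$ we write $\omega_j(S)=\sum_{v\in S}\omega_j(v)$. The next lemma, proved by ball growing as in~\cite{lr}, says that the weights are small on average everywhere in the graph.

\begin{lemma}\label{lem:partition}
In polynomial time one can find $\calC_1,\ldots,\calC_J$ such that each cluster of $\calC_j$ lies in a ball $B(c,2^j)$, and
\begin{equation}\label{eq:weights}
\omega_j(S)\le2|B(S,2^{j+2})|\qquad\text{for all }S\subseteq V\text{ and }0\le j\le J.
\end{equation}
\end{lemma}

\begin{proof}
Inequality~\eqref{eq:weights} is clear for $j=0$. Assume it for $j-1$. Write $\omega=\omega_{j-1}$ and $\beta(u)=|B(u,2^{j-4})|$. We remove clusters one at a time from a set $R$, initially $V$, until it is empty.

Choose a \emph{center} $c\in R$ with maximum $\beta(c)$. For $v\in R$, let $\delta(v)$ be the distance from $R\cap B(c,2^{j-3})$ to $v$ in the induced graph $G[R]$ with lengths $\ell_j$. For integers $t\ge0$ put
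\[
A_t=\{v\in R:\delta(v)\le t2^{j+1}\},\qquad m_t=\omega(A_t)+\beta(c).
\]
Take the smallest $t$ with $m_{t+1}\le\frac{17}{16}m_t$. The new cluster is $\{v\in R:\delta(v)\le t2^{j+1}+2^j\}$, and we call $A_{t+1}\setminus A_t$ its \emph{shell}.

\medskip\noindent{\bf Claim 1.} $A_{t+1}\subseteq B(c,2^j)$.

\medskip\noindent
Let $Q=\log\bigl(3|B(c,2^{j+2})|/\beta(c)\bigr)>1$ and $T=\lfloor16Q\rfloor\ge12Q$. Every $u\in R\cap B(c,2^j)$ satisfies $\beta(u)\le\beta(c)$ and $B(u,2^{j+3})\supseteq B(c,2^{j+2})$. So $2+\gamma_j(u)\ge Q$, and every edge at $u$ has length at least $64Q$. A path in $G[R]$ that starts in $B(c,2^{j-3})$ and leaves $B(c,2^j)$ uses more than $2^{j-1}$ such edges. Its length therefore exceeds $T2^{j+1}$, which shows that $A_T\subseteq B(c,2^j)$. By the induction hypothesis,
\[
m_T\le2|B(c,3\cdot2^j)|+\beta(c)\le2^Q\beta(c)\le2^Qm_0.
\]
Since $(17/16)^{12}>2$, the sequence $m_0,\ldots,m_T$ cannot grow by a factor of more than $17/16$ at every step. Hence $t<T$, and the claim follows. In particular, the cluster lies in $B(c,2^j)$.

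\medskip\noindent{\bf Claim 2.} Every vertex that is not padded at scale $j$ belongs to a shell.

\medskip\noindent
Such a vertex $v$ is joined to another cluster by a path of length less than $2^j$. Consider the first cluster that removes a vertex of this path. At that moment the path lies in $R$, and the cluster does not contain all of it. So the path has a vertex with $\delta\le t2^{j+1}+2^j$ and a vertex with $\delta>t2^{j+1}+2^j$. It follows that $t2^{j+1}<\delta(v)<(t+1)2^{j+1}$, as claimed.

\medskip
Now fix $S$ and consider the clusters whose shells meet $S$. Each of these shells has weight at most $\frac1{16}(\omega(A_t)+\beta(c))$. The sets $A_t$ are pairwise disjoint, since they lie in different clusters. The balls $B(c,2^{j-4})$ are pairwise disjoint, since different centers are at distance more than $2^{j-3}$. By Claim~1, all these sets and balls lie in $B(S,2^{j+1})$. As $\omega\ge1$, the total weight of the shells that meet $S$ is at most
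\[
\tfrac18\,\omega\bigl(B(S,2^{j+1})\bigr)\le\tfrac14|B(S,2^{j+2})|.
\]
By Claim~2, $\omega_j(S)\le|S|+|B(S,2^{j+2})|$, which gives~\eqref{eq:weights}.
\end{proof}

We will use the following two consequences of the lemma:
\begin{equation}\label{eq:mass}
\omega_J(V)\le2n,\qquad \omega_{j-1}(C)\le2|B(c,3\cdot2^j)|\le6D2^j\quad\text{for }C\in\calC_j\text{ with center }c.
\end{equation}

\subsection{Shifting the clusters}

Give each cluster $C\in\calC_j$ an integer \emph{shift} $a_C$ with $|a_C|<2^j$. Clusters at different scales are regarded as distinct. Define
\begin{equation}\label{eq:layout}
f(v)=\sum_{j=1}^J\mathrm{sgn}(a_{C_j(v)})\cdot\min\{|a_{C_j(v)}|,\ \phi_j(v)\}.
\end{equation}
Let $uv$ be an edge. If $C_j(u)=C_j(v)$, then $|\phi_j(u)-\phi_j(v)|\le\ell_j(uv)$. Otherwise both $\phi_j(u)$ and $\phi_j(v)$ are at most $\ell_j(uv)$. In either case the $j$-th terms of $f(u)$ and $f(v)$ differ by at most $2\ell_j(uv)$. By~\eqref{eq:lengths}, the stretch of $f$ is $O(\log n)$ for every choice of shifts.

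For a positive integer $w$, consider the triangular distribution on $\Z$,
\[
\Lambda_w(x)=\frac{\max\{w-|x|,0\}}{w^2}=\frac{|x-w|-2|x|+|x+w|}{2w^2}.
\]
Suppose that the shifts at scales greater than $j$ have been fixed. Draw the others independently, using $\Lambda_{2^i}$ at scale $i$. Let $F_j(x)$ be the expected size of the bucket $f^{-1}(x)$.

Let $i\le j$ be the largest scale at which $v$ is padded. Then $\omega_j(v)=4^{j-i}$, and the $i$-th term of $f(v)$ has distribution $\Lambda_{2^i}$ and is independent of the other terms. Therefore
\begin{equation}\label{eq:mixture}
\text{the distribution of $f(v)$ is a mixture of translates of $\Lambda_w$, where }w=2^j/\sqrt{\omega_j(v)}.
\end{equation}
If there is no such $i$, then $w=1$, and~\eqref{eq:mixture} holds because $\Lambda_1$ is a point mass. Since $\Lambda_w\le1/w$, we obtain from~\eqref{eq:mass} that
\begin{equation}\label{eq:start}
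\|F_J\|_\infty\le\omega_J(V)/2^J\le2D.
\end{equation}

\subsection{Choosing the shifts}

We fix the shifts from scale $J$ down to scale $1$, so that $F_{j-1}$ stays close to $F_j$. The tool is a standard form of the Beck--Fiala theorem~\cite{bf}. We include its short proof.

\begin{lemma}\label{lem:bf}
For each $C$ in a finite set, let a finite family of rational vectors $u_{C,a}$ with $\|u_{C,a}\|_1\le\Delta$ be given. Let $\theta_{C,a}\ge0$ be rational numbers with $\sum_a\theta_{C,a}=1$. In polynomial time one can choose an index $a_C$ for each $C$ so that
\[
\Bigl\|\sum_Cu_{C,a_C}-\sum_{C,a}\theta_{C,a}u_{C,a}\Bigr\|_\infty\le2\Delta.
\]
\end{lemma}

\begin{proof}
We modify the variables $\theta_{C,a}$ until all are integers. Call a variable \emph{floating} if it lies in $(0,1)$, and suppose there are $s>0$ floating variables. Call a coordinate $x$ \emph{active} if the sum of $|u_{C,a}(x)|$ over the floating variables exceeds $2\Delta$. Fewer than $s/2$ coordinates are active. An index $C$ with a floating variable has at least two, so there are at most $s/2$ such indices.

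Hence we can move the floating variables in a nonzero direction that preserves all the sums $\sum_a\theta_{C,a}$ and all active coordinates of $\sum_{C,a}\theta_{C,a}u_{C,a}$. We move until some variable reaches $0$ or $1$, and repeat. Once a coordinate is inactive, its total further change is at most $2\Delta$.
\end{proof}

A cluster at scale $j$ may affect about $2^j$ buckets, so using the buckets themselves as coordinates would be too costly. We use weighted Faber--Schauder coefficients instead. For a finitely supported $F:\Z\to\mathbb{R}$ define
\[
(T_jF)(x)=\begin{cases}
F(x)&\text{if $2^j$ divides $x$,}\\[1mm]
\bigl(\frac32\bigr)^i\Bigl(F(x)-\frac{F(x-h)+F(x+h)}2\Bigr)&\text{if $x$ is an odd multiple of $h=2^{j-i}$, $1\le i\le j$.}
\end{cases}
\]

\begin{lemma}\label{lem:transform}
Every such $F$ satisfies $\|F\|_\infty\le3\|T_jF\|_\infty$. If $F$ is a translate of $\Lambda_w$ with $w\le2^{j-1}$, then $\|T_jF\|_1\le7\cdot2^j/w^2$.
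\end{lemma}

\begin{proof}
For $h=2^{j-i}$, the maximum of $|F|$ on $h\Z$ exceeds its maximum on $2h\Z$ by at most $(2/3)^i\|T_jF\|_\infty$. The first statement follows from $1+\sum_{i\ge1}(2/3)^i=3$.

For the second statement, observe that
\[
|x-y|-\tfrac12\bigl(|x-h-y|+|x+h-y|\bigr)=-\max\{h-|x-y|,0\}.
\]
For fixed $y$, this is nonzero for at most one odd multiple $x$ of $h$, and its absolute value is at most $h$. By the second formula for $\Lambda_w$, the odd multiples of $h$ contribute at most $(3/2)^i\cdot2h/w^2=2(3/4)^i2^j/w^2$ to $\|T_jF\|_1$. The sum over $i\ge1$ is at most $6\cdot2^j/w^2$. Finally, the support of $F$ contains at most one multiple of $2^j$, which contributes at most $1/w\le2^j/w^2$.
\end{proof}

Suppose that the shifts at scales greater than $j$ are fixed. For $C\in\calC_j$ and $|a|<2^j$, let $F_{C,a}(x)$ be the expected number of vertices $v\in C$ with $f(v)=x$, given that $a_C=a$. This does not depend on the other shifts at scale $j$. Hence
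\[
F_j=\sum_{C\in\calC_j}\sum_a\Lambda_{2^j}(a)F_{C,a},\qquad\text{and, once the $a_C$ are chosen,}\qquad F_{j-1}=\sum_{C\in\calC_j}F_{C,a_C}.
\]
By~\eqref{eq:mixture} for $j-1$, Lemma~\ref{lem:transform} and~\eqref{eq:mass},
\[
\|T_jF_{C,a}\|_1\le\sum_{v\in C}\frac{28\,\omega_{j-1}(v)}{2^j}\le168D.
\]
We choose the shifts $a_C$ by Lemma~\ref{lem:bf}, with $u_{C,a}=T_jF_{C,a}$ and $\theta_{C,a}=\Lambda_{2^j}(a)$. Then
\[
\|F_{j-1}-F_j\|_\infty\le3\|T_j(F_{j-1}-F_j)\|_\infty\le1008D.
\]
All these vectors are supported on an interval of length $O(n)$. They can be computed exactly in polynomial time, by convolving the distributions of the terms in~\eqref{eq:layout}.

At the end no randomness is left, and $F_0(x)=|f^{-1}(x)|$. By~\eqref{eq:start}, the load of $f$ is at most $2D+1008DJ$. Proposition~\ref{prop:sort} now gives our second result.

\begin{theorem}\label{th:poly}
Given a graph of local density $D$, a deterministic polynomial-time algorithm finds an ordering of bandwidth $O(D\log n\log(2n/D))$. In particular, {\sc Bandwidth} has a polynomial-time $O(\log^2n)$-approximation.\qed
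\end{theorem}

The bound passes from components to the whole graph because $D\log(2n/D)$ is, up to a constant factor, nondecreasing in $D\le n$. For $r>n^{1/9}$ we have $\log n<9\log r$, so Theorems~\ref{th:sqrt} and~\ref{th:poly} together cover all values of $r$.

\begin{corollary}\label{cor:all}
For every $r\ge2$, {\sc Bandwidth} has a randomized $O(\log^2r)$-approximation running in $O^*(2^{n/r})$ time and polynomial space.\qed
\end{corollary}

\section{Complexity remarks}
\label{sec:remarks}

Can the ratio $O(\sqrt{\log r})$ be improved? For constant $r$ it can, provided that the announced refutations of ETH are correct.

\begin{proposition}\label{prop:eth}
Assume that for every $\delta>0$, 3-SAT with $s$ variables can be solved in time $2^{\delta s}s^{O(1)}$. Then for all constants $\epsilon>0$ and $r\ge1$, {\sc Bandwidth} has a $(1+\epsilon)$-approximation in $O^*(2^{n/r})$ time.
\end{proposition}

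\begin{proof}
Let $q=\lceil3/\epsilon\rceil$. If $b\le q^2$, we use Saxe's exact algorithm~\cite{saxe}, which takes polynomial time for bounded $b$. Otherwise put $m=\lceil b/q\rceil$ and $k=\lceil n/m\rceil$. A layout $f:V\to\{1,\ldots,k\}$ of stretch at most $q$ and load at most $m$ exists, and any layout with this stretch and load yields bandwidth less than $(q+1)m\le(1+\epsilon)b$.

If $k$ exceeds a suitable constant $k_0(q,r)$, then Lemma~\ref{lem:small} is fast enough. If not, we introduce a variable for each statement $f(v)\le i$. Monotonicity in $i$ and the stretch are expressed by clauses of length two. The size of each bucket is checked by a counting circuit with $O(n)$ gates. This gives a 3-CNF formula with $O(k_0n)$ variables, and we solve it with $\delta$ small enough.
\end{proof}

At the other end, the natural goal is ratio $O(\sqrt{\log r})$ for all $r\le n$. For $r=n$ this would be a polynomial-time algorithm within a factor of $O(\sqrt{\log\log n})$ of the hardness bound of~\cite{dfu}. We have not reached this goal: for $r>n^{1/9}$ we prove only $O(\log^2r)$. The restriction comes from Lemma~\ref{lem:round}, where a single decorrelated solution has to control all $k$ buckets. We did not optimize the exponent $1/9$.

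Local density alone cannot give such a ratio, since bounded-degree expanders have $D=O(n/\log n)$ and bandwidth $\Omega(n)$. By Theorem~\ref{th:poly}, the largest possible value of $\bw(G)/D$ thus lies between $\Omega(\log n)$ and $O(\log^2n)$. Its exact order remains open.

\end{document}
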